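\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\hg}{\hat{\mathfrak{g}}}
\newcommand{\hG}{\hat{G}}
\newcommand{\hM}{\hat{M}}
\newcommand{\hT}{\hat{T}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
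\DeclareMathOperator{\lt}{lt}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}
\title[Wheel conditions for derived Hecke algebras]{Wheel conditions for derived Hecke algebras and $q$-commuting schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the derived spherical Hecke algebra of a split reductive group over a local field in terms of the root datum. The coefficient prime $\ell$ is odd and pretty good, and the residue cardinality $q$ has arbitrary order $e$ modulo $\ell$. The answer is an algebra of differential forms glued by wheel conditions. Its pieces are indexed by the parabolic subgroups of the Weyl group having an elliptic regular element for the eigenvalue $q$. We also prove that the same algebra over $\CC$ is the invariant Koszul homology of the scheme $\{(g,x)\mid \Ad(g)x=\zeta x\}$, for any root of unity $\zeta$. In particular, the invariant functions on this scheme form a reduced ring. In both settings we determine the irreducible components of the spectrum.
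\end{abstract}

\maketitle

\section{Introduction}

The derived Hecke algebra was introduced by Venkatesh \cite{Ven19} to produce degree-shifting operators on the cohomology of arithmetic groups. Let $G$ be a split reductive group over a nonarchimedean local field $F$ with ring of integers $\fo$ and residue field $\FF_q$. Put $K=G(\fo)$ and $\Lambda=\ZZ/\ell^r$, where $\ell\nmid q$. The algebra in question is
\[
 \cH=\Ext^*_{G(F)}\bigl(\Lambda[G(F)/K],\Lambda[G(F)/K]\bigr).
\]
Its degree zero part is described by the Satake isomorphism. Its higher part is nonzero whenever $\ell$ divides $|G(\FF_q)|$.

If $q=1$ in $\Lambda$ and $\ell$ does not divide the order of the Weyl group $W$, then $\cH$ is the ring of $W$-invariants in the corresponding algebra of the split torus \cite[Theorem 3.3]{Ven19}. If $q$ has order $e>1$ modulo $\ell$, the algebra of the split torus lies in degree zero, and no such formula can hold. Gehrmann \cite{Geh20} proved graded commutativity under further sets of hypotheses, including most coefficient rings for $GL_2$. Feng \cite{Fen19} compared $\cH$ with a spectral Hecke algebra at Taylor--Wiles primes. Zhu \cite{Zhu20,Zhu25} relates $\cH$ to the derived endomorphisms of the structure sheaf of the unramified locus in the stack of Langlands parameters. To our knowledge, the literature contains no explicit computation of the ring $\cH$ for general $G$ and $e>1$.

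We give such a computation. Call a set $J$ of simple roots a \emph{wheel} if $W_J$ has an element which is elliptic and is regular, in Springer's sense, for an eigenvalue $\zeta$ of order $e$. For $GL_n$ and $e>1$ these are the subdiagrams of type $A_{e-1}\times\cdots\times A_{e-1}$. They correspond to Satake parameters containing cycles $(z,qz,\dots,q^{e-1}z)$, which are the wheels of \cite{FJMMT03}. Let $Y_J$ be the lattice of cocharacters orthogonal to $J$, and let $\Omega_J$ be the algebra of differential forms on the $\zeta$-fixed locus of $\ft/W_J$. We define the \emph{wheel algebra}
\[
 \cW_\Lambda\subset\prod_{J\text{ a wheel}}\Omega_J\otimes\Lambda[Y_J]
\]
by a symmetry condition and a gluing condition. For every odd pretty good prime $\ell$, and whenever $q^e=1$ in $\Lambda$, we prove that
\[
 \cH\simeq\cW_\Lambda
\]
(Theorem \ref{thm:hecke}). The condition $q^e=1$ is automatic for $\Lambda=\FF_\ell$. For $e=1$ the only wheel is $\emptyset$, and we recover Venkatesh's formula, now also for pretty good odd primes dividing $|W|$. The proof uses his torus localization and the Brauer homomorphism of Treumann--Venkatesh \cite{TV16}, applied to one nonsplit torus for each wheel.

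We next consider the complex dual group $\hG$ and the scheme
\[
 C_\zeta=\{(g,x)\in\hG\times\hg\mid \Ad(g)x=\zeta x\}.
\]
For $\zeta=1$, its invariant functions were determined by Li--Nadler--Yun \cite{LNY23} by means of Langlands duality. In type $A$, the closely related varieties of $q$-commuting matrices were studied by Chen--Lu \cite{CL19}. If $\cK_\zeta$ is the invariant Koszul complex of the equations of $C_\zeta$, we prove for every root of unity $\zeta$ that
\[
 H_*(\cK_\zeta)\simeq\cW_\CC
\]
(Theorem \ref{thm:spectral}). This is a derived Chevalley restriction theorem for $C_\zeta$. Both theorems concern cohomology rings, and we make no claim about the underlying dg algebras.

The paper is organized as follows:
\begin{itemize}[leftmargin=0.5cm]
\item Section \ref{sec:prelim} defines the wheel algebra and describes its leading terms.
\item Section \ref{sec:hecke} constructs specialization maps for $\cH$ and proves the first isomorphism.
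\item Section \ref{sec:spectral} constructs specialization maps for $\cK_\zeta$ from Kostant slices and proves the second.
\item Section \ref{sec:applications} finds the irreducible components of both spectra and the annihilator of the higher derived Hecke operators.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Root data and invariants}

Fix a root datum $(X,\Phi,Y,\Phi^\vee)$ of rank $n$, with simple roots $\Delta$, Weyl group $W$ and half-sum of positive roots $\rho$. For $J\subset\Delta$, let $\Phi_J$ and $W_J$ be the corresponding subsystem and subgroup. Let $Q_J\subset Y$ be the span of the coroots of $J$, and put
\[
 Y_J=\{\mu\in Y\mid\langle\alpha,\mu\rangle=0\text{ for all }\alpha\in J\}.
\]
Fix a $W$-invariant Euclidean inner product on $Y_\RR$. Then $Y_J\perp Q_J$, and we regard $Y_J$ as a subgroup of $Y/Q_J$. For antidominant $\lambda\in Y$, put $D(\lambda)=\{\alpha\in\Delta\mid\langle\alpha,\lambda\rangle=0\}$. We shall use the standard fact that, for $I,D\subset\Delta$ and $u\in W$,
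\begin{equation}\label{eq:parabolic}
 u\Phi_I\subset\Phi_D\quad\Longrightarrow\quad u'u(I)\subset D\ \text{ for some }u'\in W_D.
\end{equation}

A prime $\ell$ is \emph{pretty good} \cite{Her13} if $X/\ZZ\Psi$ and $Y/\ZZ\Psi^\vee$ have no $\ell$-torsion for any $\Psi\subset\Phi$. This holds if $\ell\nmid|W|$. It holds for all primes in the case of $GL_n$, and for all odd primes in the case of symplectic and special orthogonal groups. Such a prime is not a torsion prime. Hence, by Steinberg \cite{Ste75}, a finite $\ell$-subgroup of a maximal torus has connected centralizer in characteristic different from $\ell$. In particular, the pointwise stabilizer in $W_J$ of a subset of $Y/\ell Y$ is generated by the reflections in the roots of $\Phi_J$ vanishing on it.

We work in one of two settings:
\begin{itemize}[leftmargin=1cm]
\item[(M)] $\ell$ is odd and pretty good, $S=\ZZ_\ell$, and $\Lambda=\ZZ/\ell^r$;
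\item[(C)] $S=\Lambda=\CC$.
\end{itemize}
In both, $\zeta\in S^\times$ is a root of unity of order $e$, and $\ft=Y\otimes S$.

By \cite{Dem73}, $R_J=\Sym(X\otimes S)^{W_J}$ is a polynomial ring on homogeneous generators. Their degrees $d_1,\dots,d_n$ are the degrees of $W_J$. Put $\fc_J=\Spec R_J$. The fixed locus $\fc_J^\zeta$ of scaling by $\zeta$ is the affine space whose coordinates are the generators of degree divisible by $e$. We set
\[
 \Omega_J=\Omega^*(\fc_J^\zeta)\otimes\Lambda .
\]
For $f$ of polynomial degree $d$ we put $\deg f=2d$ and $\deg df=2d-1$. An inclusion $I\subset J$ gives a restriction map $\Omega_J\to\Omega_I$, written $c\mapsto c|_I$. An element $u\in W$ with $u(I)=J$ gives an isomorphism $u\colon\Omega_I\to\Omega_J$. In this case $I$ and $J$ are called \emph{associate}.

\subsection{Wheels}

For $w\in W$ put $E_w=\ker(w-\zeta)\subset\ft$. An element $w\in W_J$ is \emph{regular in $W_J$} if no root of $\Phi_J$ vanishes on $E_w$. It is \emph{elliptic in $W_J$} if its fixed space is $(Y_J)_\RR$. We recall the following results, which hold over the fraction field of $S$.
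\begin{enumerate}[label={\rm(S\arabic*)},leftmargin=1cm]
\item The maximal spaces among the $E_w$, $w\in W_J$, are $W_J$-conjugate and have dimension $\dim\fc_J^\zeta$ \cite[Theorem 3.4]{Spr74}.
\item The regular elements of $W_J$, if there are any, form one conjugacy class. They satisfy $w^e=1$, have eigenvalues $\zeta^{1-d_i}$, and their spaces $E_w$ are maximal \cite[Theorem 4.2]{Spr74}.
\item Let $E$ be maximal, and let $\Gamma_E$ be the image in $GL(E)$ of its stabilizer in $W_J$. Then $E/\Gamma_E\simeq\fc_J^\zeta$ \cite{DL95,LS99}.
\end{enumerate}

\begin{Definition}
A subset $J\subset\Delta$ is a \emph{wheel} if $W_J$ contains an element $w_J$ which is both regular and elliptic in $W_J$. We fix such an element and put $E_J=E_{w_J}$.
\end{Definition}

The empty set is always a wheel, and it is the only one if $e=1$. By (S2), $J$ is a wheel exactly when $e$ is a regular number of each component of $J$ and divides none of its exponents. The values of $e$ for each type are as follows (cf. \cite{RLYG12}):
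\[
\begin{array}{c|l}
A_m& m+1\\
B_m,\ C_m&\text{even divisors of }2m\\
D_m&\text{even divisors of }m;\ \text{divisors of }2m-2\text{ not dividing }m-1\\
E_6&3,6,9,12\\
E_7&2,6,14,18\\
E_8&2,3,4,5,6,8,10,12,15,20,24,30\\
F_4&2,3,4,6,8,12\\
G_2&2,3,6
\end{array}
\]

The next lemma is close to the Sylow theory of Brou\'e--Malle \cite{BM92}.

\begin{Lemma}\label{lem:bigwheel}
Every $D\subset\Delta$ contains a wheel $J$ such that $E_J$ is maximal for $W_D$ and the following hold.
\begin{enumerate}[label={\rm(\arabic*)},leftmargin=0.7cm]
\item Every element of $W_D$ stabilizing $E_J$ agrees on $E_J$ with a product $u_1u_2$, where $u_1\in W_J$, $u_2\in W_D$ and $u_2(J)=J$.
\item For every wheel $I\subset D$ there is $u\in W_D$ with $u(I)\subset J$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For a subspace $E$, let $\Phi(E)$ be the set of roots in $\Phi_D$ vanishing on $E$. Its Weyl group $W(E)$ is the pointwise stabilizer of $E$ in $W_D$.

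Take $E$ maximal. The elements of $W_D$ acting on $E$ by $\zeta$ form a coset of $W(E)$. Exactly one of them, say $w$, preserves a chosen positive system $\Phi(E)^+$. Let $\Psi$ consist of the roots of $\Phi_D$ vanishing on the fixed space of $w$. Then $w$ is an elliptic element of the Weyl group of $\Psi$. Since $w$ fixes the sum of the positive coroots of $\Phi(E)$, we have $\Psi\cap\Phi(E)=\emptyset$, so $w$ is also regular. After conjugating, we may assume $\Psi=\Phi_J$ and $w=w_J$.

An element stabilizing $E$ can be multiplied by an element of $W(E)$ so that it preserves $\Phi(E)^+$. It then commutes with $w$, by the uniqueness of $w$, and hence normalizes $\Phi_J$. This proves (1).

For (2), use (S1) to replace $(E,w,\Psi)$ by a conjugate with $E_I\subset E$. Since $\Phi(E_I)\cap\Phi_I=\emptyset$, a generic vector of $(Y_I)_\RR$ lies in an open chamber of $W(E_I)$. This chamber is preserved by $w_I$. Let $v$ be a generic fixed vector of $w$. After conjugating by $W(E_I)$, we may assume that $v$ lies in the closed chamber. Now $w_I^{-1}w\in W(E_I)$, so $w_I^{-1}v=w_I^{-1}wv$ is a $W(E_I)$-conjugate of $v$ in the same closed chamber. Hence $w_Iv=v$, and therefore $\Phi_I\subset\Psi$. We conclude by \eqref{eq:parabolic}.
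\end{proof}

\subsection{Differential forms}

\begin{Lemma}\label{lem:summand}
In setting {\rm(M)}, let $w^e=1$ and $E=E_w$. Let $\Psi\subset\Phi$ be $w$-stable. Then $E\cap\Psi^\perp$ is a direct summand of $E$, and its reduction modulo $\ell^m$ is the set of elements of $E/\ell^m$ killed by $\Psi$. In particular, a root vanishing on $E/\ell$ vanishes on $E$.
\end{Lemma}

\begin{proof}
As $\ell$ is pretty good, $\ft\to\Hom(\ZZ\Psi,\ZZ_\ell)$ is surjective. Since $e$ divides $\ell-1$, the induced map of $\zeta$-eigenspaces is a surjection of free $\ZZ_\ell$-modules. This gives the first assertion. For the second, take $\Psi$ to be the $w$-orbit of the root.
\end{proof}

\begin{Lemma}\label{lem:solomon}
Suppose that $w\in W_D$ satisfies $w^e=1$ and that $E=E_w$ is maximal for $W_D$. Then restriction gives an isomorphism $\Omega_D\simeq(\Omega^*(E)\otimes\Lambda)^{\Gamma_E}$.
\end{Lemma}

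\begin{proof}
In setting (C) this is (S3) together with Solomon's theorem \cite{Sol63}. In setting (M), the map $E\to\fc_D^\zeta$ is a finite map between affine spaces of the same dimension over $\ZZ_\ell$. It is therefore flat, of degree $|\Gamma_E|$ by (S3). As $\ell$ is odd, $\Gamma_E$ acts faithfully on $E/\ell$. So modulo $\ell$ the extension of function fields is Galois with group $\Gamma_E$. By normality, $\fc_D^\zeta$ is still the quotient of $E$.

We check that this quotient is tamely ramified in codimension one. A nontrivial inertia group is the pointwise stabilizer in $\Gamma_E$ of a hyperplane $H\subset E/\ell$. Let $\Psi$ be the set of roots of $\Phi_D$ vanishing on $H$. It is $w$-stable. By Steinberg's theorem, the inertia group is represented by products of reflections in $\Psi$, so it fixes $E\cap\Psi^\perp$. By Lemma \ref{lem:summand}, this lattice has corank at most one in $E$. The inertia group thus embeds in $\ZZ_\ell^\times$, and its order is prime to $\ell$.

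An invariant form on $E/\ell$ descends to a rational form on the quotient. At the generic point of a divisor, the quotient map is \'etale locally $(x_1,x_2,\dots)\mapsto(x_1^m,x_2,\dots)$ with $\ell\nmid m$. So the descended form is regular in codimension one, and hence everywhere. This shows that the complex of free $\ZZ_\ell$-modules
\[
 0\to\Omega^*(\fc_D^\zeta)\to\Omega^*(E)\xrightarrow{(\gamma-1)_\gamma}\bigoplus_{\gamma\in\Gamma_E}\Omega^*(E)
\]
is exact modulo $\ell$. By induction on $r$ it is exact modulo $\ell^r$.
\end{proof}

\begin{Proposition}\label{prop:limit}
Restriction identifies $\Omega_D$ with the set of families $c_I\in\Omega_I$, indexed by the wheels $I\subset D$, such that $c_{I'}|_I=c_I$ for $I\subset I'$ and $uc_I=c_{u(I)}$ for $u\in W_D$ with $u(I)\subset D$.
\end{Proposition}

\begin{proof}
Take $J$ as in Lemma \ref{lem:bigwheel}. By Lemma \ref{lem:solomon}, both $\Omega_D$ and $\Omega_J$ embed in the forms on $E_J$. This gives injectivity.

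Given a family, Lemma \ref{lem:bigwheel}(1) shows that the restriction of $c_J$ to $E_J$ is invariant under the stabilizer of $E_J$ in $W_D$. Hence $c_J=c|_J$ for some $c\in\Omega_D$. Since $W_D$ acts trivially on $\Omega_D$, Lemma \ref{lem:bigwheel}(2) gives $c_I=c|_I$ for all $I$.
\end{proof}

\subsection{The wheel algebra}

We write $z^\mu$ for the basis elements of a group algebra, and $f[\mu]$ for the coefficient of $z^\mu$ in $f$.

\begin{Definition}\label{def:wheelalgebra}
The \emph{wheel algebra} $\cW_\Lambda$ consists of the families $f=(f_J)$, indexed by wheels, with $f_J\in\Omega_J\otimes\Lambda[Y_J]$ and the following properties.
\begin{enumerate}[label={\rm(W\arabic*)},leftmargin=1.1cm]
\item If $u(I)=J$, then $f_J[u\mu]=\zeta^{\langle\rho,u\mu-\mu\rangle}\,u(f_I[\mu])$ for all $\mu\in Y_I$.
\item If $I\subset J$, then $f_I$ and $f_J$ have the same image in $\Omega_I\otimes\Lambda[Y/Q_J]$.
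\end{enumerate}
\end{Definition}

For a real number $s$, let $\cW_{\le s}$ consist of the families with $f_J[\mu]=0$ whenever $|\mu|>s$. Define $\cW_{<s}$ similarly. The norms of elements of $Y$ form a discrete set, so we may argue by induction on $s$.

\begin{Lemma}\label{lem:leading}
Let $f\in\cW_{\le s}$, and let $\lambda$ be antidominant with $|\lambda|=s$. There is a unique $\lt_\lambda(f)\in\Omega_{D(\lambda)}$ whose restriction to every wheel $J\subset D(\lambda)$ is $f_J[\lambda]$. The sequence
\begin{equation}\label{eq:leading}
 0\to\cW_{<s}\to\cW_{\le s}\xrightarrow{(\lt_\lambda)}\bigoplus_{\lambda\ \mathrm{antidominant},\ |\lambda|=s}\Omega_{D(\lambda)}
\end{equation}
is exact.
\end{Lemma}

\begin{proof}
If $J\subset D(\lambda)$, every element of $\lambda+Q_J$ other than $\lambda$ has norm greater than $s$. So (W2) gives $f_J[\lambda]|_I=f_I[\lambda]$ for wheels $I\subset J\subset D(\lambda)$. Condition (W1) gives compatibility with $W_{D(\lambda)}$. Proposition \ref{prop:limit} now provides $\lt_\lambda(f)$.

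Let $J$ be a wheel and $\mu\in Y_J$. By \eqref{eq:parabolic}, there is $u\in W$ such that $u\mu$ is antidominant and $u(J)\subset D(u\mu)$. So if all the $\lt_\lambda(f)$ vanish, then (W1) shows that all coefficients of norm $s$ vanish.
\end{proof}

\section{The derived Hecke algebra}\label{sec:hecke}

Let $G$ be split over $\fo$ with the given root datum, split maximal torus $T$, and Borel subgroup $TU$. Let $P_J\supset M_J$ be the standard parabolic and Levi subgroups. Let $\varpi$ be a uniformizer and $p$ the residue characteristic.

We work in setting (M), with $\ell\ne p$ and with $\zeta$ the Teichm\"uller lift of $q$. Let $\ell^a$ be the exact power of $\ell$ dividing $q^e-1$, and assume $r\le a$. Then $q=\zeta$ in $\Lambda$. All cohomology has coefficients in $\Lambda$ unless otherwise stated.

\subsection{Cohomology of finite reductive groups}

For a wheel $J$, choose a maximal torus $T_J\subset M_J$ over $\fo$ on whose cocharacters Frobenius acts by $w_J^{-1}$. It splits over the unramified extension of degree $e$, where we conjugate it to $T$ inside $M_J$. Let $A_J$ be the Sylow $\ell$-subgroup of $T_J(\FF_q)$, lifted to $T_J(\fo)$. The operator $qw_J^{-1}-1$ is $\ell^a$ times a unit on $E_J$, and is invertible on the other eigenspaces. After fixing a primitive $\ell^a$-th root of unity, we thus have
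\[
 A_J=E_J/\ell^a\subset\ft/\ell^a .
\]

Cohomology rings of the following kind go back to \cite{Qui72,Kle82}. We use Quillen's construction of the generators, since we need its naturality.

\begin{Proposition}\label{prop:finite}
There are isomorphisms of graded algebras $\theta_D\colon\Omega_D\to H^*(M_D(\FF_q))$, for $D\subset\Delta$, compatible with inclusions and with association. For a wheel $J$, the restriction map $H^*(M_J(\FF_q))\to H^*(A_J)$ is injective.
\end{Proposition}

\begin{proof}
Write $M=M_D$. Since $\ell$ is not a torsion prime, the geometric \'etale cohomology of $BM$ is $R_D\otimes\Lambda$, concentrated in even degrees. The Hochschild--Serre spectral sequence then gives
\[
 R_D\otimes\Lambda=\bigoplus_dH^{2d}(BM_{\FF_q},\Lambda(d)).
\]
Pull back along $B(M(\FF_q))\times\Spec\FF_q\to BM_{\FF_q}$. If $e\nmid d$, the target vanishes, since $q^d-1$ is a unit. If $e\mid d$, then $\Lambda(d)=\Lambda$, and a class $f$ maps to
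\[
 c(f)+\epsilon\,c'(f)\in H^{2d}(M(\FF_q))\oplus\epsilon H^{2d-1}(M(\FF_q)),
\]
where $\epsilon$ generates $H^1(\FF_q,\Lambda)$. As $\epsilon^2=0$, the map $c$ is a homomorphism on the coordinate ring of $\fc_D^\zeta$, and $c'$ is a derivation over $c$. Since $\ell$ is odd, $f\mapsto c(f)$ and $df\mapsto c'(f)$ define an algebra map $\theta_D$. It has the asserted compatibilities by construction.

Let $J\subset D$ be a wheel. We restrict to $A_J$ and extend scalars to $\FF_{q^e}$, which multiplies $\epsilon$ by the unit $e$. The class $f$ becomes the corresponding polynomial in the first Chern classes of the characters $\chi$ of $T_J$. By Kummer theory, $c_1(\chi)$ pulls back to $x_\chi+\epsilon y_\chi$. Here $x_\chi\in H^2(A_J)$ is the Bockstein class of $\chi|_{A_J}$, and $y_\chi\in H^1(A_J)$ is a fixed unit times the reduction of $\chi|_{A_J}$ modulo $\ell^r$.

Since $r\le a$, these classes identify $H^*(A_J)$ with $\Omega^*(E_J)\otimes\Lambda$. Moreover $f(x+\epsilon y)=f(x)+\epsilon\,df$. Hence $\theta_D$ followed by restriction to $A_J$ is restriction of forms to $E_J$, up to rescaling the differentials by a unit. By Lemma \ref{lem:solomon}, this composite is injective when $E_J$ is maximal for $W_D$. This applies when $D=J$, and for general $D$ it applies to the wheel of Lemma \ref{lem:bigwheel}.

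It remains to bound the order of $H^i(M(\FF_q))$. By \cite[Theorem 12.2]{Fri82}, $B(M(\FF_q))$ has the mod $\ell$ cohomology of the homotopy fixed points of Frobenius on $BM$. The $E_2$-term of the resulting Eilenberg--Moore spectral sequence is the Koszul homology of the elements $(q^{d_j}-1)f_j$ in $R_D\otimes\FF_\ell$, where the $f_j$ are the basic invariants. As a graded vector space this is $\Omega_D/\ell$. By d\'evissage, $H^i(M(\FF_q))$ has order at most that of the degree $i$ part of the free $\Lambda$-module $\Omega_D$. So the injection $\theta_D$ is bijective.
\end{proof}

From now on we identify $\Omega_D$ with $H^*(M_D(\FF_q))$. It is then also the cohomology of $M_D(\fo)$ and of $P_D(\fo)$, since these groups map onto $M_D(\FF_q)$ with pro-$p$ kernels.

\subsection{Fixed points and transfers}

Put $\cX=G(F)/K$, with base point $o$. We use the model of \cite[Section 2.3]{Ven19}. An element $h\in\cH$ assigns to $(x,y)\in\cX^2$ a class $h(x,y)\in H^*(G_{xy})$, where $G_{xy}\subset G(F)$ is the stabilizer. The assignment is $G(F)$-equivariant and is supported on finitely many orbits. The product is
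\begin{equation}\label{eq:product}
 (h_1h_2)(x,x')=\sum_{y\in G_{xx'}\backslash\cX}\cores_{G_{xyx'}}^{G_{xx'}}\bigl(h_1(x,y)\cup h_2(y,x')\bigr).
\end{equation}
The orbits are represented by $(o,\lambda(\varpi)o)$ with $\lambda$ antidominant. The stabilizer $K_\lambda$ of this pair contains $M_{D(\lambda)}(\fo)$ and is an extension of $M_{D(\lambda)}(\FF_q)$ by a pro-$p$ group. Thus, as a module,
\begin{equation}\label{eq:cartan}
 \cH=\bigoplus_{\lambda\ \mathrm{antidominant}}\Omega_{D(\lambda)}.
\end{equation}

Fix a wheel $J$ and put $A=A_J$. For a subgroup $A'\subset A$, its centralizer $L_{A'}$ is a reductive group scheme over $\fo$, with connected fibres by Steinberg's theorem. Its roots are the roots which are trivial on $A'$.

\begin{Lemma}\label{lem:fixed}
For every subgroup $A'\subset A$ we have $\cX^{A'}=L_{A'}(F)o$. The stabilizer in $A$ of any point of $\cX$ is a direct summand of $A$, and its index is $1$ or a multiple of $\ell^a$.
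\end{Lemma}

\begin{proof}
Let $F'/F$ be a finite unramified extension splitting $T_J$, with integers $\fo'$. Let $T_JU'$ be a Borel subgroup over $\fo'$. Write a point $x\in\cX^{A'}$ as $uto$, with $u\in U'(F')$ and $t\in T_J(F')$. The possible choices of $u$ form a coset of a pro-$p$ group, and this coset is stable under conjugation by $A'$. Since $|A'|$ is prime to $p$, some choice of $u$ commutes with $A'$. Thus $x$ is a Galois-fixed point of $L_{A'}(F')/L_{A'}(\fo')$. By Lang's theorem and Hensel's lemma, it lies in $L_{A'}(F)o$.

Now let $A'$ be the stabilizer of $x$ in $A$, and let $\Psi$ be the set of roots trivial on $A'$. It is $w_J$-stable, because $w_J$ acts on $A$ by a scalar. An element of $A$ killed by $\Psi$ is central in $L_{A'}$, so it fixes $x\in L_{A'}(F)o$. Hence $A'$ is the subgroup of $A$ killed by $\Psi$, and Lemma \ref{lem:summand} applies.
\end{proof}

\begin{Lemma}\label{lem:mackey}
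Let $C\supset A$ be a compact subgroup of $G(F)$. Let $c(y)\in H^*(C_y)$, $y\in\cX$, be a $C$-equivariant family with finite support. Then
\[
 \Bigl(\sum_{y\in C\backslash\cX}\cores_{C_y}^Cc(y)\Bigr)\Big|_A=\sum_{y\in\cX^A}c(y)|_A .
\]
\end{Lemma}

\begin{proof}
By the double coset formula, the left side is $\sum_{y\in A\backslash\cX}\cores_{A_y}^A(c(y)|_{A_y})$. As $A_y$ is a direct summand, $c(y)|_{A_y}$ is the restriction of a class on $A$. Its corestriction is $[A:A_y]$ times that class, which is zero unless $A_y=A$.
\end{proof}

\subsection{Specialization maps}

Let $J\subset\Delta$ be arbitrary, and let $P$ be a parabolic subgroup over $\fo$ with Levi factor $M_J$. The Kottwitz homomorphism $M_J(F)\to Y/Q_J$ is trivial on $M_J(\fo)$ and sends $\mu(\varpi)$ to $\mu$. Inflate it to $P(F)$. Since $\cX=P(F)o$, we obtain a $P(\fo)$-invariant map $\kappa_P\colon\cX\to Y/Q_J$. Define
\begin{equation}\label{eq:sigma}
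 \sigma_P(h)=\sum_{y\in P(\fo)\backslash\cX}\cores_{P(\fo)_y}^{P(\fo)}\bigl(h(o,y)\bigr)\,z^{\kappa_P(y)}\ \in\ \Omega_J\otimes\Lambda[Y/Q_J],
\end{equation}
and put $\sigma_J=\sigma_{P_J}$.

\begin{Proposition}\label{prop:heckemap}
The maps $\sigma_J$, for $J$ a wheel, define a homomorphism of graded algebras $\sigma\colon\cH\to\cW_\Lambda$.
\end{Proposition}

\begin{proof}
Let $J$ be a wheel, $A=A_J$ and $L=L_A$. By Lemma \ref{lem:summand}, the roots of $L$ are those vanishing on $E_J$. Since $w_J$ is regular, $L\cap M_J=T_J$. So for each $P$ as above, $L\cap P=T_JU_P$ is a Borel subgroup of $L$ over $\fo$. Since $w_J$ is elliptic, $T_J(F)/T_J(\fo)=Y_J$. Lemma \ref{lem:fixed} and the Iwasawa decomposition of $L$ give
\[
 \cX^A=\bigsqcup_{\mu\in Y_J}U_P(F)\mu(\varpi)o .
\]
Lemma \ref{lem:mackey} now shows that
\begin{equation}\label{eq:brauer}
 \sigma_P(h)|_A=\sum_{\mu\in Y_J}\ \sum_{y\in U_P(F)\mu(\varpi)o}h(o,y)|_A\;z^\mu .
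\end{equation}
Restriction to $A$ is injective by Proposition \ref{prop:finite}. Hence $\sigma_P(h)\in\Omega_J\otimes\Lambda[Y_J]$.

Apply Lemma \ref{lem:mackey} to \eqref{eq:product}. It shows that sending $h$ to the function $(x,y)\mapsto h(x,y)|_A$ on $\cX^A\times\cX^A$ is a homomorphism to the ordinary spherical Hecke algebra of $L$ with coefficients in $H^*(A)$. The right side of \eqref{eq:brauer} is the unnormalized Satake transform of this function. Thus $\sigma_P$ is multiplicative.

If $I\subset J$, then $\kappa_{P_J}$ is the reduction of $\kappa_{P_I}$ modulo $Q_J$. So (W2) is the double coset formula for $P_I(\fo)\subset P_J(\fo)$.

For (W1), let $u(I)=J$, and let $P$ be the conjugate of $P_I$ by a representative of $u$ in $K$. Equivariance of $h$ gives $u(\sigma_I(h)[\nu])=\sigma_P(h)[u\nu]$. Let $\Theta$ be the set of roots in the unipotent radical of $P_J$ but not in that of $P$. Let $\Theta_L\subset\Theta$ be the subset of roots of $L$. The normalized Satake transform of $L$ does not depend on the Borel subgroup containing $T_J$ \cite[Section 4]{Car79}. By \eqref{eq:brauer}, this says that
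\[
 \sigma_J(h)[\mu]=q^{\sum_{\alpha\in\Theta_L}\langle\alpha,\mu\rangle}\,\sigma_P(h)[\mu]\qquad(\mu\in Y_J).
\]
The set $\Theta\setminus\Theta_L$ is $w_J$-stable. Its roots do not vanish on $E_J$, so each of its $w_J$-orbits has $e$ elements. The pairing with $\mu$ is constant on each orbit, and $q^e=1$ in $\Lambda$. We may therefore replace $\Theta_L$ by $\Theta$ in the exponent. Finally, $\sum_{\alpha\in\Theta}\langle\alpha,u\nu\rangle=\langle\rho,u\nu\rangle-\langle\rho,\nu\rangle$ for $\nu\in Y_I$. This is (W1).
\end{proof}

\begin{Lemma}\label{lem:triangular}
Let $h$ be the element $c\in\Omega_{D(\lambda)}$ of the summand $\lambda$ in \eqref{eq:cartan}, and let $s=|\lambda|$. Then $\sigma(h)\in\cW_{\le s}$ and $\lt_\lambda\sigma(h)=c$. Moreover, $\lt_{\lambda'}\sigma(h)=0$ for every other antidominant $\lambda'$ of norm $s$.
\end{Lemma}

\begin{proof}
By \cite[(4.4.4)]{BT72}, $U(F)\mu(\varpi)o$ meets $K\lambda(\varpi)o$ only if $\mu$ lies in the convex hull of $W\lambda$. In that case either $|\mu|<s$ or $\mu\in W\lambda$. For $\mu=\lambda$, which is antidominant, the intersection is the single point $\lambda(\varpi)o$. Apply \eqref{eq:brauer} with $P=P_J$, for which $U_P\subset U$. We obtain the required vanishing, together with $\sigma_J(h)[\lambda]=c|_J$ for every wheel $J\subset D(\lambda)$.
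\end{proof}

Combining Proposition \ref{prop:heckemap} with Lemmas \ref{lem:leading} and \ref{lem:triangular}, we obtain our first main result.

\begin{Theorem}\label{thm:hecke}
Let $G$ be split reductive, and let $\ell\nmid q$ be an odd pretty good prime. Let $e$ be the order of $q$ modulo $\ell$, and let $\Lambda=\ZZ/\ell^r$ with $\ell^r\mid q^e-1$. Then
\[
 \sigma\colon\cH\stackrel{\sim}{\longrightarrow}\cW_\Lambda
\]
is an isomorphism of graded algebras.
\end{Theorem}

\begin{proof}
Filter \eqref{eq:cartan} by $|\lambda|$. By Lemma \ref{lem:triangular}, $\sigma$ is filtered, and its composite with $(\lt_\lambda)$ is the identity on each graded piece. By the exactness of \eqref{eq:leading} and induction on $s$, the map $\cH_{\le s}\to\cW_{\le s}$ is bijective.
\end{proof}

\section{The $q$-commuting scheme}\label{sec:spectral}

We now work in setting (C). Let $\hG\supset\hT$ be the complex group with character lattice $Y$ and roots $\Phi^\vee$. Use an invariant form to identify the Lie algebra of $\hT$ with $\ft$. Let
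\[
 \cK_\zeta=\bigl(\cO(\hG\times\hg)\otimes\textstyle\bigwedge^*\hg^*\bigr)^{\hG}
\]
be the invariant Koszul complex of the map $(g,x)\mapsto\Ad(g)x-\zeta x$. It is the algebra of functions on the derived fixed stack of scaling by $\zeta$ on $\hg/\hG$, and $H_0(\cK_\zeta)=\cO(C_\zeta)^{\hG}$.

The derived fixed locus of $\zeta$ on $\fc_J$ is likewise given by the Koszul complex of the elements $(\zeta^{d_j}-1)f_j$. Its homology is $\Omega_J$, naturally in equivariant maps, by the Hochschild--Kostant--Rosenberg theorem.

\subsection{Specialization maps}

Fix simple root vectors in $\hg$. For $J\subset\Delta$, let $n_J$ be the sum of those indexed by $J$. Let $\hM_J$ be the standard Levi subgroup, with Lie algebra $\fm_J$ and centre $Z_J$. The character group of $Z_J$ is $Y/Q_J$. Let $\fb_J^-\subset\fm_J$ be the negative Borel subalgebra, with unipotent group $U_J^-$. By Kostant \cite[Theorem 1.2]{Kos78}, $U_J^-$ acts freely on $n_J+\fb_J^-$ with quotient $\fc_J$. Thus
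\[
 \cS_J:=(n_J+\fb_J^-)/Z_JU_J^-\simeq\fc_J\times BZ_J .
\]

Choose $\zeta^{1/2}$ and put $t=(2\rho)(\zeta^{1/2})\in\hT$. The map $x\mapsto\zeta\Ad(t)^{-1}x$ gives an automorphism of $\cS_J$, which is scaling by $\zeta$ on $\fc_J$. The natural map $\cS_J\to\hg/\hG$ intertwines it with scaling by $\zeta$. On fixed stacks, this map sends $(x,z)$, with $z\in Z_J$, to $(zt,x)$. Pullback gives an algebra homomorphism
\[
 \hat\sigma_J\colon H_*(\cK_\zeta)\longrightarrow\Omega_J\otimes\CC[Y/Q_J].
\]

\begin{Proposition}\label{prop:spectralmap}
The maps $\hat\sigma_J$, for $J$ a wheel, define a homomorphism $\hat\sigma\colon H_*(\cK_\zeta)\to\cW_\CC$. Moreover, for arbitrary $I\subset J$ and any class $h$, the elements $\hat\sigma_I(h)$ and $\hat\sigma_J(h)$ have the same image in $\Omega_I\otimes\CC[Y/Q_J]$.
\end{Proposition}

\begin{proof}
We begin with the last assertion. The vector $n_{J\setminus I}$ is fixed by $Z_JU_I^-$. So $(\tau,x)\mapsto x+\tau n_{J\setminus I}$ defines a map
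\[
 \mathbb A^1\times(n_I+\fb_I^-)/Z_JU_I^-\longrightarrow\hg/\hG .
\]
It is compatible with the automorphisms above, acting trivially on $\mathbb A^1$. Conjugation by a suitable cocharacter of $Z_I$ rescales $\tau$ with positive weight and changes nothing else. Hence the pullback of $h$ is independent of $\tau$. At $\tau=0$ it is the image of $\hat\sigma_I(h)$. At $\tau=1$ the map factors through $\cS_J$ and induces the natural map $\fc_I\to\fc_J$, so we get the image of $\hat\sigma_J(h)$. This proves the assertion, and with it (W2).

Let $u(I)=J$, and choose a representative of $u$ carrying $n_I$ to $n_J$. It identifies $\cS_I$ with $\cS_J$ and sends $t$ to $z_0t$, where $z_0=(u\rho-\rho)(\zeta)\in Z_J$. Therefore
\[
 u\bigl(\hat\sigma_I(h)[\nu]\bigr)=\zeta^{\langle u\rho-\rho,u\nu\rangle}\,\hat\sigma_J(h)[u\nu]\qquad(\nu\in Y/Q_I),
\]
which gives (W1).

It remains to show that $\hat\sigma_J(h)$ is supported on $Y_J$ when $J$ is a wheel. This means that it is invariant under translation by $Z_J\cap[\hM_J,\hM_J]$. We may check this over the open subset of $\fc_J$ where the discriminant is nonzero, since that subset meets the affine space $\fc_J^\zeta$.

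The map $\cS_J\to\hg/\hG$ factors through $\fm_J/\hM_J$. Over our open subset, the latter stack is $\ft^{\rm reg}/N_{\hM_J}(\hT)$. Its fixed stack consists of pairs $(g,x)$ with $g\in\dot w\hT$, where $w$ is regular in $W_J$. By (S2), such a $w$ is elliptic. So a function on $\dot w\hT$ that is invariant under $\hT$-conjugation is invariant under translation by $(1-w)\hT=\hT\cap[\hM_J,\hM_J]$. The required invariance follows.
\end{proof}

\subsection{A filtration of perfect complexes}

Let $\cD=\Perf(\hg/\hG)$. For antidominant $\lambda$, let $V_\lambda$ be the irreducible representation of lowest weight $\lambda$. The objects $V_\lambda\otimes\cO$ generate $\cD$. Let $\cD_{\le s}$ and $\cD_{<s}$ be the thick subcategories generated by those with $|\lambda|\le s$ and $|\lambda|<s$, respectively.

Pullback to $\cS_J$ gives a functor
\[
 (\Xi_{J,\mu})_\mu\colon\cD\longrightarrow\Perf(\cS_J)=\bigoplus_{\mu\in Y/Q_J}\Perf(\fc_J).
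\]
If $\mu\in Y_J$, then $\mu$ is the unique shortest element of $\mu+Q_J$. Hence
\begin{equation}\label{eq:weights}
 \Xi_{J,\mu}(V_\lambda\otimes\cO)=0\quad\text{unless }|\mu|<|\lambda|\text{ or }\mu\in W\lambda,
\end{equation}
and $\Xi_{D(\lambda),\lambda}(V_\lambda\otimes\cO)=\cO$.

The following lemma is a form of the semiorthogonal decompositions of \cite{SV21}. The argument is of the kind used in \cite{Bez03}.

\begin{Lemma}\label{lem:sod}
The functors $\Xi_{D(\lambda),\lambda}$ induce an equivalence, after idempotent completion,
\[
 \cD_{\le s}/\cD_{<s}\stackrel{\sim}{\longrightarrow}\bigoplus_{\lambda\ \mathrm{antidominant},\ |\lambda|=s}\Perf(\fc_{D(\lambda)}).
\]
\end{Lemma}

\begin{proof}
Fix $\lambda$ of norm $s$. Let $\hat P$ be the standard parabolic subgroup of type $D(\lambda)$, with Levi factor $\hM$ and Lie algebra $\fp=\fm\oplus\fn$. Let $\nabla_\lambda$ be the direct image of $\cO\otimes\CC_\lambda$ under $\fp/\hat P\to\hg/\hG$. The projection $V_\lambda\to\CC_\lambda$ gives a map $V_\lambda\otimes\cO\to\nabla_\lambda$.

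We claim that its cone lies in $\cD_{<s}$. By the Koszul resolution of $\hG\times^{\hat P}\fp$ in $\hG/\hat P\times\hg$, the cone is built from the objects $R\Gamma(\hG/\hat P,\CC_\lambda\otimes\bigwedge^i\fn)\otimes\cO$ with $i>0$. Let $\hat\rho$ be the half-sum of the positive roots of $\hG$. By Bott's theorem, $V_\mu$ can occur only if
\[
 \mu-\hat\rho=w(\lambda+\beta-\hat\rho)
\]
for some $w\in W$, where $\beta$ is a sum of $i$ distinct roots of $\fn$. We have $w(\beta-\hat\rho)=\beta'-\hat\rho$ with $\beta'$ a sum of distinct positive roots. So $\mu-\lambda=(w\lambda-\lambda)+\beta'$ is a sum of positive roots. As $\lambda$ and $\mu$ are antidominant, $|\mu|<s$ unless $\mu=\lambda$. If $\mu=\lambda$, then $w\lambda=\lambda$ and $\beta=\hat\rho-w^{-1}\hat\rho$. This gives $(\beta,\lambda)=0$, which is impossible for $i>0$. The claim follows.

Next let $V$ be a representation all of whose weights have norm at most $s$. By adjunction, $R\Hom(V\otimes\cO,\nabla_\lambda)$ is computed by the Lie algebra cochain complex
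\[
 \bigl(\textstyle\bigwedge^*\fn^*\otimes\Sym\fp^*\otimes V^*\otimes\CC_\lambda\bigr)^{\hM}.
\]
The weights of $\fn^*$ have positive inner product with $\lambda$, and those of $\fm^*$ have inner product zero. A weight $\lambda-\nu$ of $V^*\otimes\CC_\lambda$ has positive inner product with $\lambda$ unless $\nu=\lambda$. Thus the complex reduces to
\begin{equation}\label{eq:hom}
 \cO(\fm)^{\hM}\otimes V[\lambda]^*=R_{D(\lambda)}\otimes V[\lambda]^*
\end{equation}
in degree zero, where $V[\lambda]$ is the weight space.

It follows that $\nabla_\lambda$ is right orthogonal to $\cD_{<s}$. So \eqref{eq:hom} computes the morphisms from $V\otimes\cO$ to $V_\lambda\otimes\cO$ in the quotient category. The generators of the quotient are therefore mutually orthogonal, with endomorphism rings $R_{D(\lambda)}$. The identification \eqref{eq:hom} restricts a morphism to $\fm$ and takes its component of weight $\lambda$. Restricting further to the Kostant slice is an isomorphism on $\cO(\fm)^{\hM}$, and the result is the map induced by $\Xi_{D(\lambda),\lambda}$. Our functor is thus fully faithful on generators, and it sends them to generators.
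\end{proof}

We use two standard properties of Hochschild homology twisted by an automorphism.
\begin{itemize}[leftmargin=0.7cm]
\item For the perfect stacks considered here, the twisted Hochschild homology of $\Perf$ is the complex of functions on the derived fixed stack, compatibly with pullback \cite{BFN10,GKRV22}.
\item Twisted Hochschild homology commutes with filtered colimits and takes exact sequences of categories to exact triangles \cite{HSS17}.
\end{itemize}
We normalize the first identification so that the summand $\mu$ of $\Perf(\cS_J)$ corresponds to $\Omega_Jz^\mu$. Our second main result now follows.

\begin{Theorem}\label{thm:spectral}
For every complex connected reductive group $\hG$ and every root of unity $\zeta$, the map
\[
 \hat\sigma\colon H_*(\cK_\zeta)\stackrel{\sim}{\longrightarrow}\cW_\CC
\]
is an algebra isomorphism, under which $H_i$ corresponds to families of $i$-forms. In particular, $\cO(C_\zeta)^{\hG}$ is reduced.
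\end{Theorem}

\begin{proof}
Let $H_{\le s}$ and $H_{<s}$ be the Hochschild homologies of $\cD_{\le s}$ and $\cD_{<s}$, twisted by scaling by $\zeta$. Their colimit is $H_*(\cK_\zeta)$. By \eqref{eq:weights}, $\hat\sigma$ induces maps $H_{\le s}\to\cW_{\le s}$. Lemma \ref{lem:sod} gives a long exact sequence
\[
 \cdots\to H_{<s}\to H_{\le s}\xrightarrow{\ b\ }\bigoplus_{|\lambda|=s}\Omega_{D(\lambda)}\to\cdots,
 \qquad b(h)_\lambda=\hat\sigma_{D(\lambda)}(h)[\lambda].
\]
Apply the last assertion of Proposition \ref{prop:spectralmap} to a wheel $J\subset D(\lambda)$. Since $\lambda$ is the only element of $\lambda+Q_{D(\lambda)}$ of norm at most $s$, we get $b(h)_\lambda|_J=\hat\sigma_J(h)[\lambda]$. That is, $b(h)_\lambda=\lt_\lambda\hat\sigma(h)$.

Assume by induction that $H_{<s}\to\cW_{<s}$ is bijective. Then $H_{<s}\to H_{\le s}$ is injective, so $b$ is surjective. Comparison with \eqref{eq:leading} shows that $H_{\le s}\to\cW_{\le s}$ is bijective.

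Finally, the families of $0$-forms lie in a product of integral domains, so they form a reduced ring.
\end{proof}

\section{Applications}\label{sec:applications}

In this section $\Lambda$ is $\FF_\ell$ or $\CC$. Thus $\cW_\Lambda$ is either $\cH$ or $H_*(\cK_\zeta)$. Let $\cW^{(0)}$ be its subalgebra of $0$-forms. This subalgebra is reduced, and the forms of positive degree make up a nilpotent ideal. Hence $\cW^{(0)}$ is the reduced quotient of $\cW_\Lambda$.

\subsection{Irreducible components}

\begin{Lemma}\label{lem:separate}
For every wheel $J$ there is $f\in\cW^{(0)}$ such that $f_I\neq0$ exactly when $I$ is associate to $J$. If $J\ne\emptyset$, then $f$ can be chosen of positive degree.
\end{Lemma}

\begin{proof}
For a wheel $I$, put $\delta_I=\prod_{\alpha\in\Phi_I}\alpha\in R_I$. Its image in $\Omega_I$ is nonzero, by the regularity of $w_I$ and Lemma \ref{lem:summand}. If $I'\subsetneq I$ is a wheel, then $w_{I'}$ is not elliptic in $W_I$. By (S2) it is not regular in $W_I$ either. So $\delta_I$ vanishes on $E_{I'}$, and $\delta_I|_{I'}=0$ by Lemma \ref{lem:solomon}.

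For $\alpha\in\Delta\setminus I$, choose a nonzero $\mu_\alpha\in Y_I\cap Q_{I\cup\{\alpha\}}$, and put
\[
 g_I=\delta_I\prod_{\alpha\in\Delta\setminus I}(1-z^{\mu_\alpha}).
\]
Let $u\bullet$ denote the algebra isomorphism appearing in (W1). For $I$ associate to $J$, define $f_I=\prod u\bullet g_{I'}$, where the product is over all pairs $(I',u)$ with $u(I')=I$. Put $f_I=0$ for the other wheels.

Then (W1) holds. For $I$ associate to $J$, the element $f_I$ is a nonzero multiple of $g_I$. It therefore restricts to zero on every smaller wheel, and maps to zero in $\Omega_I\otimes\Lambda[Y/Q_{I'}]$ for every $I'\supsetneq I$. This gives (W2).
\end{proof}

\begin{Corollary}\label{cor:components}
The irreducible components of the spectra of $\cH_{\rm red}$ and of $\cO(C_\zeta)^{\hG}$ correspond bijectively to the association classes of wheels. The component of $J$ has dimension
\[
 n-|J|+\#\{i\mid e\text{ divides the degree }d_i\text{ of }W_J\}.
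\]
\end{Corollary}

\begin{proof}
The subalgebra of degree zero is the classical spherical Hecke algebra or $\cO(\hG)^{\hG}$. It maps onto the invariants in $\Lambda[Y]$ of the action in (W1). Consider the finitely generated subalgebra of $\cW^{(0)}$ generated by it and by the image of $R_\Delta$.

The coordinate ring of each irreducible variety $\fc_J^\zeta\times\Spec\Lambda[Y_J]$ is finite over this subalgebra. Indeed, $R_J$ is finite over $R_\Delta$, and $\Lambda[Y_J]$ is a submodule of the quotient $\Lambda[Y/Q_J]$ of $\Lambda[Y]$. So $\Spec\cW^{(0)}$ is the union of the images of these varieties under finite maps. Associate wheels have the same image by (W1). For non-associate wheels, neither image contains the other, by Lemma \ref{lem:separate}.
\end{proof}

\begin{Remark}
For $GL_n$ and $e>1$, there is one component for each $0\le m\le n/e$, and it has dimension $n-m(e-2)$. For $GL_2$ and $q\equiv-1$ modulo $\ell$, Definition \ref{def:wheelalgebra} gives
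\[
 \cH\simeq\bigl(\FF_\ell[\tau,\upsilon^{\pm1},c]\otimes\textstyle\bigwedge[dc]\bigr)\big/(\tau c,\ \tau\,dc),
 \qquad\deg c=4,\quad\deg dc=3,
\]
where $\tau$ and $\upsilon$ are the usual generators of $\cH^0$.
\end{Remark}

\subsection{The annihilator of the higher Hecke operators}

Let $T_\lambda\in\cH^0$ be the characteristic function of $K\lambda(\varpi)K$. Up to normalization, its Satake transform is the Hall--Littlewood polynomial with parameter $q^{-1}$. The equivalence of (2) and (3) below is thus an analogue modulo $\ell$, for all root systems, of the Hall--Littlewood basis of the wheel ideal in \cite{FJMMT03}.

\begin{Corollary}
Let $\Lambda=\FF_\ell$ and $e>1$. For $h\in\cH^0$, the following are equivalent:
\begin{enumerate}[label={\rm(\arabic*)},leftmargin=0.7cm]
\item $h\cdot\cH^{>0}=0$;
\item $\sigma_\emptyset(h)$ maps to zero in $\Lambda[Y/Q_J]$ for every nonempty wheel $J$;
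\item $h$ is a linear combination of those $T_\lambda$ for which $e$ divides no degree of $W_{D(\lambda)}$.
\end{enumerate}
\end{Corollary}

\begin{proof}
By (W2), condition (2) says that $\sigma_J(h)=0$ for all nonempty wheels $J$. This implies (1), because $\Omega_\emptyset=\Lambda$. The converse follows by multiplying $h$ by the elements of Lemma \ref{lem:separate}.

Suppose that $e$ divides no degree of $W_{D(\lambda)}$. Then $K_\lambda$ has no element of order $\ell$. For a nonempty wheel $J$ we have $A_J\ne1$, so $A_J$ has no fixed point in $K\lambda(\varpi)o$. Hence $\sigma_J(T_\lambda)=0$ by \eqref{eq:brauer}, and (3) implies (2).

Conversely, assume (2) and subtract from $h$ all terms of this kind. If the remainder is nonzero, choose $\lambda$ of maximal norm in its support. The wheel $J\subset D(\lambda)$ of Lemma \ref{lem:bigwheel} has $E_J\neq0$ by (S1), so it is nonempty. Then $\sigma_J(h)[\lambda]\neq0$ by Lemma \ref{lem:triangular}, which is a contradiction.
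\end{proof}

\begin{thebibliography}{FJMMT03}

\bibitem[BFN10]{BFN10} D. Ben-Zvi, J. Francis, D. Nadler, \emph{Integral transforms and Drinfeld centers in derived algebraic geometry}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Bez03]{Bez03} R. Bezrukavnikov, \emph{Quasi-exceptional sets and equivariant coherent sheaves on the nilpotent cone}, Represent. Theory 7 (2003).

\bibitem[BM92]{BM92} M. Brou\'e, G. Malle, \emph{Th\'eor\`emes de Sylow g\'en\'eriques pour les groupes r\'eductifs sur les corps finis}, Math. Ann. 292 (1992).

\bibitem[BT72]{BT72} F. Bruhat, J. Tits, \emph{Groupes r\'eductifs sur un corps local I}, Publ. Math. IH\'ES 41 (1972).

\bibitem[Car79]{Car79} P. Cartier, \emph{Representations of $p$-adic groups: a survey}, Proc. Sympos. Pure Math. 33, Part 1 (1979).

\bibitem[CL19]{CL19} X. Chen, M. Lu, \emph{Varieties of modules over the quantum plane}, arXiv:1910.02198.

\bibitem[Dem73]{Dem73} M. Demazure, \emph{Invariants sym\'etriques entiers des groupes de Weyl et torsion}, Invent. Math. 21 (1973).

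\bibitem[DL95]{DL95} J. Denef, F. Loeser, \emph{Regular elements and monodromy of discriminants of finite reflection groups}, Indag. Math. 6 (1995).

\bibitem[FJMMT03]{FJMMT03} B. Feigin, M. Jimbo, T. Miwa, E. Mukhin, Y. Takeyama, \emph{Symmetric polynomials vanishing on the diagonals shifted by roots of unity}, Int. Math. Res. Not. (2003), arXiv:math/0209126.

\bibitem[Fen19]{Fen19} T. Feng, \emph{The spectral Hecke algebra}, arXiv:1912.04413.

\bibitem[Fri82]{Fri82} E. Friedlander, \emph{\'Etale homotopy of simplicial schemes}, Ann. of Math. Studies 104, Princeton, 1982.

\bibitem[GKRV22]{GKRV22} D. Gaitsgory, D. Kazhdan, N. Rozenblyum, Y. Varshavsky, \emph{A toy model for the Drinfeld--Lafforgue shtuka construction}, Indag. Math. 33 (2022).

\bibitem[Geh20]{Geh20} L. Gehrmann, \emph{Gelfand's trick for the spherical derived Hecke algebra}, arXiv:2008.02235.

\bibitem[Her13]{Her13} S. Herpel, \emph{On the smoothness of centralizers in reductive groups}, Trans. Amer. Math. Soc. 365 (2013).

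\bibitem[HSS17]{HSS17} M. Hoyois, S. Scherotzke, N. Sibilla, \emph{Higher traces, noncommutative motives, and the categorified Chern character}, Adv. Math. 309 (2017).

\bibitem[Kle82]{Kle82} S. Kleinerman, \emph{The cohomology of Chevalley groups of exceptional Lie type}, Mem. Amer. Math. Soc. 39 (1982).

\bibitem[Kos78]{Kos78} B. Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. 48 (1978).

\bibitem[LS99]{LS99} G. Lehrer, T. Springer, \emph{Intersection multiplicities and reflection subquotients of unitary reflection groups I}, in: Geometric group theory down under, de Gruyter, 1999.

\bibitem[LNY23]{LNY23} P. Li, D. Nadler, Z. Yun, \emph{Functions on the commuting stack via Langlands duality}, arXiv:2301.02618.

\bibitem[Qui72]{Qui72} D. Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. 96 (1972).

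\bibitem[RLYG12]{RLYG12} M. Reeder, P. Levy, J.-K. Yu, B. Gross, \emph{Gradings of positive rank on simple Lie algebras}, Transform. Groups 17 (2012).

\bibitem[Sol63]{Sol63} L. Solomon, \emph{Invariants of finite reflection groups}, Nagoya Math. J. 22 (1963).

\bibitem[SV21]{SV21} \v{S}. \v{S}penko, M. Van den Bergh, \emph{Semi-orthogonal decompositions of GIT quotient stacks}, Selecta Math. 27 (2021).

\bibitem[Spr74]{Spr74} T. Springer, \emph{Regular elements of finite reflection groups}, Invent. Math. 25 (1974).

\bibitem[Ste75]{Ste75} R. Steinberg, \emph{Torsion in reductive groups}, Adv. Math. 15 (1975).

\bibitem[TV16]{TV16} D. Treumann, A. Venkatesh, \emph{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. 183 (2016).

\bibitem[Ven19]{Ven19} A. Venkatesh, \emph{Derived Hecke algebra and cohomology of arithmetic groups}, Forum Math. Pi 7 (2019), e7.

\bibitem[Zhu20]{Zhu20} X. Zhu, \emph{Coherent sheaves on the stack of Langlands parameters}, arXiv:2008.02998.

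\bibitem[Zhu25]{Zhu25} X. Zhu, \emph{Tame categorical local Langlands correspondence}, arXiv:2504.07482.

\end{thebibliography}
\end{document}
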